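\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\one}{\mathbf 1}
\newcommand{\hl}{\tilde\Lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\fr}{fr}

\title[Algebraic polyhedra of dimension 4]
{Real Algebraic Sets of Dimension 4:\\ A Combinatorial Characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give necessary and sufficient combinatorial conditions for a finite
simplicial complex of dimension at most four to be semialgebraically
homeomorphic to a real algebraic set. The conditions can be tested by an
algorithm. In particular, one can decide whether a three-dimensional
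polyhedron is the link of a point in a real algebraic set.
\end{abstract}
\maketitle

Which polyhedra are real algebraic sets? Sullivan \cite{Su} showed that an
algebraic set is \emph{euler}: all its links have even euler
characteristic. This condition is sufficient up to dimension two
\cite{BD}, \cite{AK2}. In dimension three Akbulut and King \cite{AK2} found
four more obstructions and proved that the list is then complete.

In dimension four McCrory and Parusi\'nski \cite{MP2} found $2^{43}-43$
independent obstructions, and left their sufficiency open. Previte
\cite{Pr} used resolution towers to obtain some necessary conditions and
some sufficient ones. To our knowledge no condition has been shown to be
both; see the accounts in \cite{A}, \cite{GT}, \cite{MP3}.

This paper gives such a condition. To a complex $K$ of dimension at most
four we attach a finite set of combinatorial objects called tiles. We
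prove that $|K|$ is algebraic if and only if it is euler and there is a
list of tiles satisfying certain parity and connectivity conditions
(Theorem \ref{t:main}). The list can be taken of bounded length, so the
question is decidable. No subdivision of $K$ is involved. The algorithm is
very far from practical, and we have not tried to improve it.

Section \ref{s:prelim} collects results on algebraically constructible
functions and on approximation. In section \ref{s:cond} we define tiles
and prove that the conditions are finite and necessary. A tile records the
corners of a resolution tower, in the sense of \cite{AK2}, for the Zariski
closure of the $3$-skeleton. This closure can be arbitrarily complicated
inside each simplex, and the tile keeps only bounded information about it.
The work lies in showing that nothing essential is lost.

The main tool is developed in section \ref{s:top}. Three hypersurfaces can
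be cut and reglued cyclically within the algebraic category, provided the
operation is repeated $2^j$ times in parallel. Since a $3$-cycle has odd
order, the repetition does no harm. In this way an algebraic set with the
right numerical data can be given the right topology. In section
\ref{s:suff} we assemble the tiles into such a set.

We call a polyhedron \emph{algebraic} if it is semialgebraically
(equivalently, PL) homeomorphic to a real algebraic set. Thus a compact
space of dimension at most four is homeomorphic to an algebraic set exactly
when one of its triangulations passes our test. We do not prove that
triangulations which are not PL equivalent give the same answer.

Algebraic sets and regular maps are as in \cite{BCR}. By a \emph{divisor}
we mean a finite union of smooth hypersurfaces in general position. The
connected components of these hypersurfaces are its \emph{walls}. The
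components of their intersections, and of the ambient manifold, are the
\emph{closed strata}. The corresponding open strata are \emph{cells}, and
those of dimension zero are \emph{corners}. On a noncompact set, ``small''
means smaller, with the first few derivatives, than a suitable positive
continuous semialgebraic function. Any regular function becomes small on
multiplication by $c(1+|x|^2)^{-N}$.

\section{Constructible functions and approximation}\label{s:prelim}

\subsection{Known results}
The link operator $\Lambda$ takes a constructible function to the function
whose value at $x$ is its euler integral over the link of $x$. Put
$\hl=\frac12\Lambda$. We have $\Lambda\Lambda=2\Lambda$, and
$\int\Lambda\delta\,d\chi=0$ on a compact set. Suppose $\delta$ is supported
in dimension $\le j$. If $j$ is odd and $\Lambda\delta=0$, or if $j$ is even
and $\Lambda\delta=2\delta$, then $\delta$ is supported in dimension $<j$
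\cite[1.3]{MP2}. We also use the following facts.

\smallskip
(A) The \emph{algebraically constructible} functions are the sums of signs
of polynomials. They are preserved by regular pullback and by $\hl$
\cite{MP1}, \cite{PS}. They include the characteristic functions of Zariski
constructible sets, and the set on which one of them is odd is Zariski
constructible.

(B) Let $\varphi$ be an integer-valued function of constant parity, locally
constant off an algebraic divisor in a compact nonsingular algebraic set.
It is generically algebraically constructible if and only if the average of
its values on the two sides is generically algebraically constructible on
the divisor (Bonnard \cite{Bo}; see \cite[\S3]{MP3}).

(C) A basic set of orderings of a field can be defined by two strict
inequalities unless it meets some $8$-element fan in exactly one element. A
fan is an affine space over $\mathbb Z/2$ on which signs are affine
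functions. Every fan is compatible with a valuation on whose residue field
it induces at most two orderings (Br\"ocker; see \cite{ABR}).

(D) If $D\subset M$ and $Z$ are compact algebraic sets and $g:D\to Z$ is
regular, then $M\cup_gZ$ is an algebraic set containing $Z$. The map from
$M$ is regular, and biregular on $M\setminus D$ \cite[2.6.1]{AK2}.

(E) Semialgebraic families are generically trivial \cite[9.3.2]{BCR}, and
families of Nash manifolds are generically Nash trivial \cite{CS}. Compact
manifolds of dimension $\le3$ which are homeomorphic relative to the
boundary are PL homeomorphic relative to it. Compact PL manifolds of
dimension $\le4$ have unique smoothings. We pass freely between compact PL
and semialgebraic objects, and between compact smooth and Nash ones
\cite{Sh}.

\subsection{Approximation}
The three lemmas of this subsection adapt the methods of
\cite[Chapters II, V]{AK2}.

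\begin{lem}\label{l:germ}
Let $N$ be a compact smooth manifold, possibly with boundary. Let $L$ be a
compact algebraic set on which all vector bundles are algebraic, embedded
in the interior of $N$ as a submanifold or a divisor. Let $f$ be a smooth
map from $N$ to a nonsingular algebraic set $T$, regular on $L$. Then $N$
can be embedded with codimension $0$, relative to $L$, in a nonsingular
algebraic set $A\supset L$ carrying a regular map which approximates $f$ and
equals $f$ on $L$.
\end{lem}

\begin{proof}
Choose a map to a Grassmannian $G$, regular on $L$, inducing a stable inverse
of $TN$. Together with $f$ it lifts to an embedding in $T\times G\times\R^a$,
biregular on $L$. For large $a$ the normal bundle is the restriction of an
algebraic bundle, so near $N$ a smooth section of that bundle defines $N$
transversally. Approximate it by a regular section vanishing on $L$, and let
$A$ be the set of transverse zeros.
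\end{proof}

\begin{lem}\label{l:tognoli}
Let $N$ be a closed smooth manifold in which a neighborhood of $L$ is
identified with a neighborhood of a compact algebraic set $L$ in a
nonsingular algebraic set. Let $T$ be compact, nonsingular and algebraic, and
let $f:N\to T\times\R^l$ be smooth, and regular near $L$. Suppose $N\to T$ is
bordant to a regular map. For every $r$ there are a nonsingular algebraic set
$N'\supset L$, a diffeomorphism $h:N\to N'$ fixing $L$, and a regular map $f'$
such that $f'h$ approximates $f$ and agrees with it to order $r$ along $L$.
\end{lem}

\begin{proof}
Except for the order of contact this is \cite[2.8.4]{AK2}. Recall the
argument. Let $Q\to T$ be the regular map. Embed the double of the bordism in
$T\times\R^l\times\R^a\times\R$, with last coordinate $t$, so that it meets
$t=0$ transversally in $N\sqcup Q$, extends $f$, and is algebraic near
$L\cup Q$. As in Lemma \ref{l:germ}, approximate it by a union of components
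of a nonsingular algebraic set. Then approximate the function which is $t$ on
these components and $1$ on the others. Its zero set is $N'\sqcup Q$, and $Q$
can be removed. Near $L\cup Q$ the equations being approximated are already
regular, so all corrections can be taken in any power of the ideal of
$L\cup Q$.
\end{proof}

Let $M$ be compact, nonsingular and algebraic, with a divisor whose smooth
algebraic components $D_i$ are defined by sections $s_i$ of line bundles. Let
$N$ be a smooth manifold whose walls are defined by sections $v_j$. A smooth
map $f:N\to M$ is \emph{monomial} if
\begin{equation}\label{e:mono}
s_i\circ f=\lambda_i\prod_jv_j^{a_{ij}},\qquad\lambda_i\text{ nowhere zero}.
\end{equation}
Induce the line bundle of $v_j$ by a map $\ell_j:N\to\RP^b$. Then
$(f,\ell,v,\lambda)$ maps $N$ to the algebraic set $\mathcal U$ of all tuples
$(y,\ell,v,\lambda)$ with $s_i(y)=\lambda_i\prod v_j^{a_{ij}}$ and
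$\lambda_i\ne0$. This set is nonsingular and submerses onto the space of
pairs $(\ell,v)$. Approximation of monomial maps will mean approximation of
their lifts to $\mathcal U$. By the submersion property, a small perturbation
on a union of closed strata extends to $N$.

We call $f$ \emph{log \'etale} at a point if its differential is an
isomorphism between the bundles of vector fields tangent to the two divisors.
This is an open condition. So if $f$ is log \'etale on the closure of a top
cell and maps that cell diffeomorphically onto a cell of $M$, its
approximations do the same.

A connected compact nonsingular algebraic set is \emph{good} if all its
vector bundles are algebraic. A divisor is good if its closed strata are.

\begin{lem}\label{l:mono}
Let $N$ be a connected closed smooth manifold whose divisor $L$ has a good
algebraic structure. Let $M$ be good, $\dim M\le2$, and let $f:N\to M$ be
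monomial and regular on $L$. Then the structure of $L$ extends to a good
structure on $N$ for which $f$ is approximated, relative to $L$, by a regular
monomial map.
\end{lem}

\begin{proof}
Every bundle on $L$ is algebraic, since it is so on each wall and the
clutching isomorphisms can be approximated by regular ones. Hence maps from
$L$ to Grassmannians can be approximated by regular maps
\cite[13.3.1]{BCR}. Choose $\ell_j$ and $v_j$ regular on $L$. On a wall not
mapped into $D_i$ the section $\lambda_i$ is then regular. On the other walls
we make it regular by a perturbation which does not change $f|L$.

Add maps to Grassmannians, regular on $L$, inducing generators of $KO(N)$.
Apply Lemma \ref{l:germ} with target the product of $\mathcal U$ and these
Grassmannians. Then apply Lemma \ref{l:tognoli}, where $T$ is the product of
$M$, the projective spaces and the Grassmannians, and $\R^l$ receives the
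$v_j$. The mod $2$ homology of $T$ is algebraic, hence so are all its bordism
classes. Finally project $v_j$ orthogonally to $\ell_j$. For large $r$,
\eqref{e:mono} still holds, with nearby $\lambda_i$.
\end{proof}

\section{The combinatorial conditions}\label{s:cond}

Let $K$ be a finite simplicial complex of dimension at most $4$, and suppose
$X=|K|$ is euler. The function $\varphi=\hl\one_X$ has a constant integer
value $\varphi(\sigma)$ on each open simplex $\sigma$. It is $0$ on a
$4$-simplex, and it is $1-m$ on a $3$-simplex lying in $2m$ simplices of
dimension $4$.

\subsection{Cubes}
A \emph{$k$-cube}, $0\le k\le3$, is $\R^k$ divided into $3^k$ strata by the
signs of the coordinates, with the data below. The coordinate hyperplanes are
its \emph{walls}, the open half-axes its \emph{ends}, and the open strata its
\emph{orthants}.
\begin{enumerate}
\item[(C1)] Each wall has a \emph{level} in $\{0,\dots,k-1\}$. If $k>0$ some
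wall has level $0$. At most one has level $2$. The level of a stratum is the
least level of a wall containing it, and is $k$ for an orthant.
\item[(C2)] Each stratum of level $j$ has a \emph{label}, a simplex of $K$ of
dimension $\ge j$. If $s$ lies in the closure of $t$, the label of $s$ is a
face of the label of $t$, with equality when the levels are equal.
\item[(C3)] The function taking an orthant to $\varphi$ of its label is a
polynomial with integer coefficients in the signs of the coordinates.
\item[(C4)] If $k=2$ the walls are numbered $1$ and $2$. If $k=3$ each
two-dimensional stratum is cooriented.
\end{enumerate}
There are finitely many cubes. A $k$-cube models a corner in a resolution of
an algebraic set containing the $k$-skeleton. The level of a wall is the
dimension of its image, and the labels say where the strata go.

Let $j$ be the greatest level of a wall of a $k$-cube $Q$. To \emph{place $Q$
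over} a $j$-cube $Q'$ is to map the strata in the walls of level $j$ to strata
of $Q'$, preserving the origin, the levels and the labels. The map must be
induced by a map $\R^k\to\R^j$ whose components are signed monomials in the
coordinates defining walls of level $<j$.

The \emph{height} of an end is the greatest level of a wall containing it;
ends of $1$-cubes have no height. A $k$-cube is \emph{rigid} if it has a wall
of level $k-1$ and an orthant whose label has dimension exactly $k$. An end is
\emph{rigid} if it has height $k-1$ and is adjacent to such an orthant. The
rigid objects describe the $k$-skeleton itself, and will be counted exactly.
The others will matter only mod $2$.

\subsection{Tiles}
By descending induction, a \emph{$j$-tile} is a $j$-cube with a finite list of
$k$-tiles, $k>j$, whose cubes are placed over it. Repetitions are allowed. By
composing the monomial maps we see that each end of height $j$ occurring in a
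$j$-tile \emph{lies over} the origin or an end of its $j$-cube.

The \emph{type} of an end is the isomorphism class of the following data.
\begin{itemize}
\item The strata having the end in their closure, with their incidences,
levels, labels and the data (C4).
\item If the end has height $j$, the images in the $j$-cube of those of these
strata which lie in walls of level $j$.
\item The list of the types of the ends lying over it, the rigid ones with
multiplicity and the others mod $2$.
\end{itemize}
We impose three conditions on a $j$-tile and on all tiles occurring in it.
\begin{enumerate}
\item[(T1)] Among the ends of height $j$ lying over the origin, each type
occurs an even number of times.
\item[(T2)] If $j=2$, the rigid $3$-cubes can be arranged in \emph{chains}
$Q_1,\dots,Q_n$, as follows. Call $A_i$ and $B_i$ the two axes in the wall of
level $2$ of $Q_i$. The ends of $A_1$ lie over ends in wall $1$, those of
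$B_n$ lie over ends in wall $2$, and the remaining $A_i$, $B_i$ lie over the
origin. The two ends of $B_i$ have the same types as the two ends of
$A_{i+1}$.
\end{enumerate}

Let $o$ be an orthant of a $2$-tile, and choose an end bounding it. Each end
lying over this one is adjacent to two strata of level $2$. For each of these
which lies over $o$, write down the ordered pair of labels on its negative and
positive sides. Count the pairs containing a $3$-simplex with multiplicity,
and the others mod $2$. This list, with the label of $o$, is the \emph{color}
of $o$. By (T1) and (T2), the two ends bounding $o$ give the same color.

For an orthant $o$ of a $j$-tile, $j\le2$, we define the \emph{multiplicity}
at $o$ of a $(j+1)$-simplex $\sigma$. For $j=0$ it is the number of orthants
labelled $\sigma$ in the $1$-cubes over $o$. For $j=1$ it is the number of
pairs consisting of an end of a $2$-cube lying over $o$ and an adjacent
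orthant labelled $\sigma$. For $j=2$ it is the number of occurrences of
$\sigma$ in the pairs of the color.
\begin{enumerate}
\item[(T3)] The multiplicity is $1$ if the label of $o$ is a facet of
$\sigma$, and $2$ if it is $\sigma$. In the second case, if $j=2$, then
$\sigma$ occurs once as a first entry and once as a second entry.
\end{enumerate}

A \emph{tiling} of $K$ is a finite list of $0$-tiles satisfying (T1)--(T3) and
the following conditions.
\begin{enumerate}
\item[(G1)] Each vertex of $K$ is the label of exactly one of them.
\item[(G2)] Each type of end of a $1$-cube occurs an even number of times.
\item[(G3)] For each edge $e$, consider the types of the ends of $1$-cubes
labelled $e$. Join two when they occur in the same $0$-tile labelled $e$. This
graph is connected.
\item[(G4)] For each triangle $\tau$, consider the colors labelled $\tau$ which
occur. Join two when they occur over the same end labelled $\tau$ of a
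$1$-cube. This graph is connected.
\end{enumerate}
For example, if $K$ is a graph, a tiling is obtained by pairing the edges at
each vertex.

\begin{thm}\label{t:main}
Let $K$ be a finite simplicial complex of dimension at most $4$. Then $|K|$ is
semialgebraically homeomorphic to a real algebraic set if and only if $|K|$ is
euler and $K$ has a tiling. There is an algorithm which decides whether this
is so.
\end{thm}

\begin{cor}
There is an algorithm which decides whether a compact polyhedron of dimension
at most $3$ is PL homeomorphic to the link of a point in a real algebraic set.
\end{cor}

\begin{proof}
A polyhedron is such a link if and only if its suspension is algebraic. Indeed,
the suspension of the link of $0$ in $V$ is
$\{(x,t)\in V\times\R:|x|^2+t^2=\eps^2\}$.
\end{proof}

\subsection{Finiteness}
Call a tiling \emph{reduced} if it satisfies two conditions. First, in each
chain the axes $B_1,\dots,B_{n-1}$ have distinct pairs of end types. Second, no
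list contains more than two copies of a nonrigid tile; this includes the list
of $0$-tiles.

\begin{prop}\label{p:finite}
If $K$ has a tiling then it has a reduced one. The reduced tilings form a
finite set which can be computed from $K$.
\end{prop}

\begin{proof}
Suppose $B_i$ and $B_l$ have the same end types, $i<l<n$. Remove
$Q_{i+1},\dots,Q_l$ from the chain; what is left is a chain. The removed cubes
have levels $0,0,2$. Change the level $2$ to $0$, give every stratum in that
wall the label of the origin, and place these cubes directly over the
underlying $0$-cube. Their ends transverse to that wall keep their types, and
their other ends match cyclically in pairs. So we still have a tiling.

If a nonrigid tile occurs three or more times in a list, delete two copies.
This changes no parity, no multiplicity in (T3), and no graph in (G3) or (G4).
Doing so in the $2$-tiles, then the $1$-tiles, and so on, gives a reduced
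tiling.

By (T3), the number of chains in a $2$-tile and the number of rigid tiles
placed over a $1$-cube or a $0$-cube are bounded in terms of the number of
simplices. Descending induction on $j$ now gives a computable bound for the
size of a $j$-tile in a reduced tiling, and then for the tiling.
\end{proof}

\subsection{Necessity}
Suppose $X$ is identified with an algebraic set. It is euler by Sullivan's
theorem. Label each point by the open simplex containing it. We choose
algebraic sets $Y\supset Z\supset C\supset P$ of dimensions at most $3,2,1,0$,
containing the corresponding skeleta. We require $Y\setminus Z$, $Z\setminus C$
and $C\setminus P$ to be nonsingular of pure dimensions $3,2,1$, with locally
constant labels. By resolution of singularities they are the complements of
divisors $D_k$ in compact nonsingular sets $V_k$, $k=3,2,1$, which map
regularly to $X$. The level of a wall is the dimension of its image. Let $W$ be
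the union of the walls of level $2$. The choices are made in three stages.

(1) Choose $Y$, $Z$, $V_3$, $V_2$ so that $W\to Z$ lifts to a regular map
$p:W\to V_2$. Let $C$ contain the images of the other walls, of the double
curves, and of the branch curve of $p$, and also the $1$-skeleton of a
triangulation of $Z$ adapted to these. Blow up over $C$ until its ideal is
principal on $V_3$ and $V_2$. The walls of level $2$ are now disjoint. Over each
top cell of $V_2$ the map $p$ is a trivial covering with coorientable sheets.

(2) In each wall of level $1$ of $V_3$, blow up a generic curve dual to the
normal bundle. The walls of level $1$ map regularly to $V_1$. Let $P$ contain
the images of the corners, of the walls of level $0$, of a point on each
component of $V_1$, and of the critical points of the maps from closed strata to
$V_1$. Enlarge $P$ so that, except over $P$, the map $p$ has the local form
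$(u,w)\mapsto(u,\pm w^a)$. Blow up over $P$ until its ideal is principal. Then
blow up a generic curve dual to the normal bundle in each wall of level $0$ of
$V_3$. The preimage of $P$ is now the union of the walls of level $0$, and it
contains all corners.

(3) Work with projective models, and blow up points of $V_2$ until the rational
map from $W$ contracts no curve and the union of $D_2$ with the branch curve has
normal crossings. Blow up all corners once more, so that the walls can be
numbered $1$ and $2$ as in (C4). The real centers lie over $P$. By Zariski's main
theorem the normalization of $V_2$ in the function fields of $W$ maps regularly
to $W$. Its minimal resolution is therefore obtained from $W$ by blowing up
points, and we blow up these points in $V_3$. By the theorem of Hirzebruch and
Jung, the preimage in $W$ of a corner of $V_2$ now consists of corners and of
chains of projective lines, each joining a curve over wall $1$ to a curve over
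wall $2$.

Every two-dimensional cell of $V_3$ with a corner in its closure is
coorientable. Indeed, it is a sheet of $p$, or it lies in the complement of one
of the curves chosen in (2), or in a line bundle over an interval of such a
curve, or in the complement of a line in an exceptional plane from (3). Coorient
these cells. Over a cell of $V_2$ labelled by a $3$-simplex we choose the
coorientations as (T3) requires.

Each corner of $V_k$ now gives a $k$-cube, and each point of $P$ a $0$-cube. For
(C3), note that the pullback of $\varphi$ is a sum of signs of regular
functions, by (A). Where $0<|x_1|\ll\dots\ll|x_k|\ll1$ each of these signs is
zero or a signed monomial in the $\sgn x_i$. The maps to $V_2$, $V_1$ and $P$
place the cubes over one another and so define tiles.

The two extremities of a one-dimensional cell are ends of the same type. This
gives (T1) and (G2). Stage (3) gives (T2). The multiplicities count the local
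sheets of a $(j+1)$-simplex along a $j$-dimensional subset of its boundary or
interior, which gives (T3). Condition (G1) is clear. Finally (G3) and (G4) hold
because an open edge, and an open triangle with finitely many points removed, are
connected. Thus $K$ has a tiling.

\section{Changing the top stratum}\label{s:top}

\subsection{Statement}
Let $Z$ be a compact algebraic set of dimension $<n$. A \emph{model over $Z$}
consists of a compact nonsingular algebraic set $M$ of dimension $n$, a nowhere
dense algebraic subset $D$, and a regular map $g:D\to Z$. We write
$U=M\setminus D$ and $V=M\cup_gZ=Z\sqcup U$. For a subset of $U$, $\fr$ denotes
the set of its limit points in $Z$.

\begin{prop}\label{p:top}
Let $n=3$ or $4$, and let $V$ be given by a model over $Z$. Let $X'=Z\sqcup U'$
be a compact semialgebraic set with $U'$ a PL $n$-manifold. Suppose $U$ and $U'$
are partitioned into open sets $U_\sigma$ and $U'_\sigma$, indexed by finitely
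many labels, such that:
\begin{enumerate}
\item[(a)] $\fr U_\sigma\subset\fr U'_\sigma$;
\item[(b)] outside a subset of $Z$ of dimension $\le n-2$, the sets $U_\sigma$
and $U'_\sigma$ have the same number of local sheets along $Z$;
\item[(c)] if $n=3$, then $\Lambda\one_{U_\sigma}\equiv\Lambda\one_{U'_\sigma}
\pmod2$ on $Z$; if $n=4$, there is only one label, $\hl\one_{U'}$ is
integer-valued, and the set where it is odd is Zariski constructible in $Z$.
\end{enumerate}
Then there is a model over $Z$ whose space is semialgebraically homeomorphic to
$X'$, relative to $Z$. If $n=3$ and a function $\varphi$ of the label is
generically algebraically constructible on the given model, it can be kept so on
the new one.
\end{prop}

Say that $V$ and $X'$ \emph{agree off} a closed semialgebraic set $B\subset Z$ if
they have closed semialgebraic subsets, containing $Z$ and forming neighborhoods
of $Z\setminus B$, which are semialgebraically homeomorphic relative to $Z$ and
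to the labels. Identify these subsets and call them $N$.

Let $k=\dim B$ and let $c$ be an open Nash $k$-cell of $B$. Near $c$ in $V$ let
$\pi$ be a Nash retraction onto $c$ and $r$ the distance to $c$. Extend $(\pi,r)$
semialgebraically from $N$ to $X'$ near $c$, with $r>0$ off $c$. After discarding
a set of dimension $<k$ and subdividing $c$, we can trivialize $V\cup_NX'$ over
$\{(y,r):y\in c,\ 0<r\le\delta(y)\}$. Here $\delta$ is a positive Nash function
tending to $0$ at the boundary of $c$. Shrink $N$ to a regular neighborhood of
$Z$ in each fiber. The remaining parts of the fibers of $V$ and $X'$ are compact
manifolds $L=\bigsqcup L_\sigma$ and $L'=\bigsqcup L'_\sigma$ of dimension
$n-1-k$, with the same boundary. We call them the \emph{links at $c$}.

If $L_\sigma$ and $L'_\sigma$ are homeomorphic relative to the boundary for all
$\sigma$, then by (E) the agreement extends over $c$. We shall arrange this by
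descending induction on $k$.

\subsection{Algebraic cutting and pasting}
The first lemma is a form of the familiar device of removing unwanted real points
by iterated square roots; compare \cite{Sc}.

\begin{lem}\label{l:double}
Let $S$ be a connected Nash manifold with finitely many Nash functions. There is
a nonsingular algebraic set $\tilde S$, Nash diffeomorphic to $2^j$ copies of $S$
for some $j$, on which these functions are regular. It carries a regular function
$\kappa$ which separates the copies of each point.
\end{lem}

\begin{proof}
By the Artin--Mazur theorem \cite[8.4.4]{BCR}, $S$ is a component of a
nonsingular algebraic set $A$ on which the functions are regular. Compactify $A$
by a divisor whose components are defined by sections $s_i$ of metrized line
bundles. The set
\[
\{(x,e_i,z_i):|e_i|=1,\ s_i(x)=z_i^2e_i\}
\]
is compact and nonsingular, and it is a trivial covering over $A$. Each of its
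components lies over the closure of a single component of $A$. Take a polynomial
$h$ positive on those belonging to $S$ and negative on the others, adjoin a last
variable with $z_j^2=h$, and restrict to the part over $A$. The copies of $S$ are
distinguished by the signs of the $z_i$. Put $\kappa=\sum\eta_iz_i$, with
successively smaller positive regular functions $\eta_i$ on $A$.
\end{proof}

\begin{lem}\label{l:section}
Let $U_0$ be obtained by gluing nonsingular algebraic sets of dimension $n$ in
pairs along disjoint nonsingular algebraic hypersurfaces. Then $U_0$ is the zero
scheme of a regular section $\psi$ of an algebraic vector bundle on a nonsingular
algebraic set $A$.
\end{lem}

\begin{proof}
The gluing is an affine variety \cite{Fe} with normal crossings, hence a local
complete intersection in some $\R^a$. Its normal bundle is the image of a regular
idempotent matrix. Extend this matrix to a regular matrix $\Pi(x)$ on $\R^a$. The
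set $\{(x,\Theta):\Theta^2=\Theta,\ \Theta\Pi(x)=\Pi(x)\Theta\}$ is \'etale over
$\R^a$ along the graph of $\Pi|U_0$. On it the bundle $\operatorname{im}\Theta$
extends the normal bundle. Lift the identification of its dual with the conormal
bundle to a section $\psi$. This section generates the ideal of $U_0$ on a
Zariski neighborhood $A$.
\end{proof}

Suppose the two branches along each double hypersurface are cooriented by regular
vector fields. These determine a trivialization of $\operatorname{coker}d\psi$
along that hypersurface, which we lift to a regular section $e$ on $A$. By the
implicit function theorem and the Morse lemma with parameters, the equation
$\psi=\eps e$ reduces to $uv=\eps\cdot(\text{positive unit})$ transversally to the
double hypersurfaces. Elsewhere it defines a graph over $U_0$. So for a small
positive regular $\eps$, and the appropriate sign of $e$, the algebraic set
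$U_\eps=\{\psi=\eps e\}$ is $U_0$ with the negative side of each branch joined to
the positive side of the other. The identification is semialgebraic and moves
points by a small amount.

\begin{lem}\label{l:cycle}
Let $(n,k)$ be $(3,1)$, $(4,1)$ or $(4,2)$. Let $H_1,H_2,H_3$ be disjoint
cooriented hypersurfaces (points or circles) in the interior of the link
$L_\sigma$ at $c$, identified with one another. The model can be changed so that,
at generic points of $c$, the link is cut along the $H_i$ and reglued cyclically.
Near the rest of $Z$ nothing changes, up to semialgebraic homeomorphism, outside a
set of dimension $<k$. The hypotheses of Proposition \ref{p:top} are preserved.
\end{lem}

\begin{proof}
By Nash triviality the $H_i$ sweep out three Nash embeddings $\iota_i$ of
$S=c\times(0,1)\times H_1$ in $U$, with transverse Nash vector fields $\xi_i$. The
middle coordinate is $\nu=r/\delta$. Use Lemma \ref{l:double} to make $\iota_i$,
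$\xi_i$ and $\nu$ regular on $\tilde S$. Take a nonsingular compactification
$\bar S$ on which $\nu$ and $\iota_i:\bar S\to M$ are regular. Put
\[
F=\{(b,w)\in\tilde S\times\R:w^2=\tfrac12-\nu(b)\}.
\]
Let $\rho\ge0$ be a regular function on $V$ with zero set $Z$. For each $i$ we
shall connect $F$, through algebraic cylinders, to an algebraic hypersurface of
$U$ made of parallel copies of $\iota_i(S)$. We drop the index $i$ for the moment.

\emph{Separating the copies.} In $M\times\bar S$ the graph of $\iota$ consists of
transverse zeros of the section of $TM$ obtained by projecting $u-\iota(b)$ to
$T_uM$. The other zeros form a disjoint algebraic set. Blow up the zero scheme
there and divide by the equation of the exceptional divisor. We get a projective
variety $\Omega$ and a section of a bundle of rank $n$ whose real zero set is
exactly the graph. After multiplying by a form with no real zeros, we may assume
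that the global sections of the bundle separate any three complex points.

Perturb the section in two ways. First add a term which, to first order, moves the
graph by $\kappa\xi$ times a small multiple of a high power of $\rho(1-\nu)$. Then
add a small generic global section times a much higher power of $\rho$. The zero
set $\bar S'$ projects diffeomorphically to $\bar S$. By the \L ojasiewicz
inequality, its part with $\nu\le3/4$ over $U$ is embedded in $U$ as $2^j$
parallel copies of $\iota(\{\nu\le3/4\})$, ordered by $\kappa$. No other real
point of $\bar S'$ maps to this image, which we call $H$.

We must also control the complex zeros. Off a subset of codimension $3$ in $M$, the
pairs of a real and a nonreal point of $\Omega$ over the same point of $U$ form a
set of real dimension at most $n+3(n-1)$. Vanishing at both imposes $3n$
independent real conditions. So the points of $H$ with a nonreal zero above them
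lie in an algebraic set $\Sigma\subset U$ of dimension at most $n-3\le k$. Let
$H^z$ be the Zariski closure in $U$ of the image of $\bar S'$. Let
$\Delta\subset H^z$ be the algebraic set over which $\bar S'\to H^z$ is not an
isomorphism. We have shown that $\Delta\cap H\subset\Sigma$. Remove $\Sigma$ from
$U$.

\emph{The cylinders.} Let $f$ be a section of a metrized line bundle generating the
ideal of $H^z$, and let $h\ge0$ have zero set $\Delta$. Choose a regular function
$\gamma$ equal on $H^z$ to $h^a(\frac12-\nu)-\eta$, with $a$ large and $\eta>0$
small. On $H^z$ it is positive exactly on the part of $H$ below a hypersurface close
to $\nu=\frac12$. For small $\eps_1>0$ put
\[
C_1=\{(u,w,\theta):\theta\in S^1,\ f(u)=w\sin\theta,\ |w|^2=\eps_1\gamma(u)\}.
\]
This is a nonsingular algebraic set, Nash trivial over the circle. Its fiber at
$\pi/2$ is the nonsingular algebraic hypersurface $H'=\{|f|^2=\eps_1\gamma\}$ of
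$U$. Trivializing the line bundle by $df(\xi)$, we write its fiber at $0$ as a
double cover $w^2=\gamma_1$ of a Zariski open subset of $\bar S'$. The cylinder
\[
C_2=\{w^2=\gamma_1\sin^2\theta+(\tfrac12-\nu)\cos^2\theta\}
\]
joins this fiber to the cover $w^2=\frac12-\nu$ of $\bar S'$. Multiplying the
perturbation of the section by $\sin^2\theta$ gives a cylinder $C_3$ joining the
latter to $F$. All three cylinders map regularly to $U$.

\emph{Smoothing.} For each $i$ glue $U$, $C_1$, $C_2$, $C_3$ in succession along
these fibers, deleting from the fibers the points over $\Sigma$. Glue the three
copies of $F$ to three fibers of $F\times S^1$. Call the result $U_0$. Coorient by
the $\xi_i$ and $\partial/\partial\theta$, and form $U_\eps$. The field $\xi_i$
fails to be transverse to $H'_i$ near $\nu=\frac12$; we make no claim about
$U_\eps$ there.

Over $\nu<1/3$ each copy of $S$ gives the following transverse picture. There are
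three oriented lines. Each carries a chain of three circles, and the chains end on a
common circle. Smoothing absorbs the chains into the lines, and the common circle
permutes the lines cyclically. This happens $2^{j+1}$ times in succession, in the
same order on the three lines. Since $2^{j+1}$ is prime to $3$, one of the two
orientations of the common circle gives the required cycle.

\emph{Compactifying.} Let $x$ denote the coordinates of $V$. Extend $(x,\rho)$ to the
cylinders by pullback, to $F\times S^1$ by convex interpolation, and then to $A$. The
points $\iota_i(b)$ have the same $\pi$ and $r$. Hence on $U_\eps$ the map $x$
approaches $Z$ as $\rho\to0$. Let $M'$ be a nonsingular compactification of the
nonsingular part of $U_\eps$ on which $(x,\rho)$ is regular. Put $D'=\{\rho=0\}$ and
$g'=x|D'$. The parts of this model that we have not described lie over $\Sigma$ or
near $\iota_i(\{1/3\le\nu\le3/4\})$. Their limit points in $Z$ form a set of
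dimension $<k$, as required.

Conditions (a) and (b) are unaffected, and so is (c) for $n=4$. Let $n=3$. Then
$\Sigma$ can be taken finite and inside $U_\sigma$, so only $U_\sigma$ changes. Since
$\Lambda\one_U$ is even for every model, (c) is preserved.

It remains to treat $\varphi$. On the components where it has the parity of
$\varphi(\sigma)$, write it generically as the signature of a generically invertible
diagonal matrix $Q$ of regular functions. Choose the points $H_i$ off $\{\det Q=0\}$.
Make the square roots of the absolute values of the entries of $Q\circ\iota_i$ regular
on $\tilde S$. Pull $Q$ back to the cylinders. On $F\times S^1$ use $TJT$, where the
positive diagonal matrix $T$ interpolates these square roots, and $J(\theta)$ is a
polynomial loop of invertible symmetric matrices through the three matrices of signs.
Extend $Q$ to $A$ and multiply $e$ by $(\det Q)^2$. For small $\eps$ the signature of
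$Q$ on $U_\eps$ is still generically $\varphi$.
\end{proof}

\subsection{Proof of Proposition \ref{p:top}}
By (b), $V$ and $X'$ agree off a set of dimension $\le n-2$.

\subsubsection{Cells of positive dimension}
If $L_\sigma$ is empty and $L'_\sigma$ is not, compactify the set $\tilde c$ of Lemma
\ref{l:double} to $\bar c\to Z$. For a closed manifold $G$ of dimension $n-1-k$, add
the piece
\begin{equation}\label{e:piece}
\bar c\times G\times S^1,\qquad\text{attached along }\bar c\times G\times\{1\}\to Z,
\end{equation}
with label $\sigma$. So by (a) we may assume that both links are nonempty.

When the links are surfaces, $n=4$ and $k=1$, we next make their euler
characteristics equal. The function $\hl\one_{U'}-\hl\one_U$ is supported on curves,
where it equals $\pm\frac12(\chi(L')-\chi(L))$. By (A) and (c) the set where it is odd
is, up to a finite set, an algebraic curve in $\fr U'$. Add \eqref{e:piece} with
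$\bar c$ the normalization of this curve and $G=\RP^2$. The function is now generically
even. On each arc it can be made zero by adding \eqref{e:piece}, with $\bar c$ a double
cover of the arc branched at its ends and with a suitable surface $G$.

In Lemma \ref{l:cycle} take $H_3$ parallel to $H_2$, with the opposite coorientation.
The effect is to cut along $H_1$ and $H_2$ and exchange the gluings. These are the
moves of \cite{KKNO}, and they are reversible. They connect any two nonempty compact
$1$-manifolds with the same boundary. On a surface, an exchange along two small circles
attaches a tube and splits off a sphere. So every nonempty surface is equivalent, for
all large $a$, to the disjoint union of $a$ spheres and one connected nonorientable
surface. The latter is determined by the boundary and the euler characteristic. Thus
finitely many moves take $L_\sigma$ to $L'_\sigma$. Each move only subdivides $c$ into
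finitely many cells, so the process ends. Now $V$ and $X'$ agree off a finite set $B$.

\subsubsection{Points}
We adapt the spines of spheres of \cite{AK1}. By blowing up, make $D$ a divisor and
$g^{-1}(B)$ a union of walls. By Lemma \ref{l:tognoli} we may replace the complement of
a neighborhood of $D$ in $M$ by any labelled smooth manifold with the same boundary.
This preserves the property of $\varphi$ by (B), if we treat its two parities
separately.

Fix $v\in B$. Take a thin neighborhood $T$ of the walls over $v$, and delete from it a
neighborhood of the other walls. The part of its boundary facing $U$ is a copy of the
link $L$ at $v$. The closed manifold $L_\sigma\cup L'_\sigma$ bounds: for $n=3$ by (c),
and for $n=4$ because every $3$-manifold bounds. For each $\sigma$ with
$L'_\sigma\ne\emptyset$ choose a connected cobordism $R_\sigma$ from $L_\sigma$ to
$L'_\sigma$, relative to the boundary. Insert $R_\sigma$, followed by its mirror image,
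into $M$ along $L_\sigma$. Put $T'=T\cup\bigcup R_\sigma$. Collapsing $T'$ to $v$ would
produce the link $L'$. We imitate this collapse algebraically.

Triangulate $T'$ smoothly, compatibly with $D$. For each simplex, in order of
increasing dimension, choose a thin smooth ball around the part not yet covered,
overlapping the earlier balls slightly. The new ball is the product of an enlarged
truncated simplex and a normal disc. The earlier boundary spheres meet it along the
facets of the truncated simplex, and $D$ meets it along coordinate hyperplanes of the
disc. So it is cut into balls, and it removes only half-balls from the boundaries of
the regions inside the earlier balls. In the end $D$ and the spheres cut a regular
neighborhood of $T'$ into balls. Approximate the spheres by nonsingular algebraic
hypersurfaces.

Suppose we blow up a point on one of the spheres and keep only the strict transform.
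This joins the two adjacent regions by a boundary connected sum. Do so along a forest
which connects each ball to a region outside. Add the strict transforms to $D$ and map
them to $v$. They miss the walls not over $v$, so this map is regular. The new link at
$v$ is $L'$.

Now $V$ and $X'$ agree on a neighborhood of $Z$. One more application of Lemma
\ref{l:tognoli} replaces the rest of $V$ by the rest of $X'$, smoothed by (E). \qed

\subsection{Reduction from dimension 4 to dimension 3}

\begin{lem}\label{l:roots}
Let $m\ge0$ be generically algebraically constructible on a compact nonsingular
irreducible algebraic set $M$ of dimension $3$. There is a generically finite regular
map to $M$, from a compact nonsingular set of dimension $3$, whose generic fiber has
$m$ points.
\end{lem}

\begin{proof}
Since $m$ is a sum of signs, we have generically $m=m_0+(1+\sgn f)+4n$, with a
constant $m_0\in\{0,1\}$, a polynomial $f$, and $n\ge0$. The first two terms are
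realized by $M$ and by $u^2=f$. After blowing up, $n$ is locally constant off a divisor
$\bigcup D_i$. Apply (B) twice to $4n$. We find that the sum of the four values of $n$
around a double curve has constant parity on each irreducible component. In particular
the sum of the eight values at a corner is even.

Take $n$ copies of each top cell, completed to a manifold with corners. Truncate the
vertices, pair those lying over the same corner of $M$, and glue the truncating
triangles. Near such a triangle $\{\alpha,\beta,\gamma\ge0,\ \alpha+\beta+\gamma=1\}$,
with normal coordinate $t$, map to $M$ by
\[
(\pm t^a\alpha,\ \pm t^b\beta,\ \pm t^c\gamma).
\]
The signs and $a,b,c\in\{1,2\}$ are chosen so that $t>0$ and $t<0$ go to the two given
orthants. We obtain a compact manifold $S$ with faces and closed edges, but without
vertices. The map $S\to M$ extends to a log \'etale monomial map on a slight
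thickening $S^+$. The faces over $D_i$ are defined by a function $v_i$, and
$S=\{v_i\ge0\text{ for all }i\}$.

Let $L$ be the union of the edges. Its degree mod $2$ is constant over each irreducible
double curve, so its bordism class there is algebraic. Apply Lemma \ref{l:tognoli} to
$L$, with high contact at the points over the corners. Then $L$ is algebraic and maps
regularly to the double curves. Bundles on compact curves are algebraic, so the lift to
$\mathcal U$ can be made regular on $L$. By Lemma \ref{l:germ} we may now assume that
$S^+$ lies in a nonsingular algebraic set $A$, that the $v_i$ and the map to $M$ are
regular, and that $L$ is an algebraic subset. The generic fiber of $S\to M$ still has
$n$ points. The interior of $S$ is the basic set $\{h>0,\ v_i>0\}$, where the polynomial
$h$ is positive on $S$ and negative outside $S^+$.

We claim that two inequalities define $S$ generically. Otherwise, by (C), some
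$8$-element fan meets it in one ordering. Take a valuation as in (C), and split the fan
into parallel $4$-element fans $\Phi_1,\Phi_2$, each inducing one ordering of the
residue field, with $\Phi_1$ meeting $S$. As $S$ is compact, the valuation has a center
on $A$. Units have constant sign on $\Phi_1$, so two of the functions, say $v_1$ and
$v_2$, vanish on the center and take all four pairs of signs on $\Phi_1$. Hence they
take all four on $\Phi_2$. The center lies in $L$, because $L$ is algebraic. So $h$ and
the other $v_i$ are positive at both residue orderings. Thus $\Phi_2$ also meets $S$, a
contradiction.

So $S=\{f_1>0,\ f_2>0\}$ generically, and a nonsingular compactification of
$\{u_1^2=f_1,\ u_2^2=f_2\}$ realizes $4n$.
\end{proof}

\begin{prop}\label{p:43}
Let $X$ be a compact euler polyhedron, $\varphi=\hl\one_X$, and let $Y$ be a
subpolyhedron of dimension $\le3$ with $X\setminus Y$ a PL $4$-manifold. Suppose $Y$ has
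an algebraic structure for which $\varphi$ is generically algebraically constructible on
the components of dimension $3$, and the set where $\varphi$ is odd is Zariski
constructible. Then $X$ is algebraic.
\end{prop}

\begin{proof}
At a generic point of a $3$-dimensional component, $X\setminus Y$ has $2m$ sheets, where
$m=1-\varphi$. Lemma \ref{l:roots}, applied to a resolution, gives $N\to Y$ with $m$
points in the generic fiber. Take the model $N\times S^1$, attached along $N\times\{1\}$.
It satisfies (a) and (b) of Proposition \ref{p:top}. Condition (c) follows from (A) and
$\hl\one_{X\setminus Y}=\varphi-\hl\one_Y$.
\end{proof}

\section{Sufficiency. Construction of the algebraic set}\label{s:suff}

\subsection{Outline of the construction}
Let $X=|K|$ be euler, and fix a tiling. We produce a set $Y$ as in Proposition
\ref{p:43} in three steps.
\begin{enumerate}
\item We assemble the $k$-cubes into a labelled nonsingular algebraic set $V_k$, for
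$k=1,2,3$, with regular maps from the walls to the lower $V_j$.
\item From $V_1$ and $V_2$ we make an algebraic set $Z$, and embed it in $X$ so that it
contains the $2$-skeleton.
\item We choose a polyhedron $Y\supset Z$ containing the $3$-skeleton, to which
Proposition \ref{p:top} applies with the model $V_3$.
\end{enumerate}

\subsection{Step 1. Construction of $V_1$, $V_2$, $V_3$}

\subsubsection{The curve}
By (G2) we can pair the ends of the $1$-cubes by type. Joining each pair by an interval
gives a closed curve $V_1$ with marked points. Let $C$ be the graph obtained by taking one
point for each $0$-tile and attaching to it the marked points of that tile.

For an edge $e$ of $K$, regard each $0$-tile labelled $e$ as an edge of the graph in
(G3). By (G1) and (T3) there are just two further ends labelled $e$, one at each vertex of
$e$. By (G2) and (G3) there is an Euler trail from the type of the first to the type of
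the second. We pair the ends labelled $e$ along this trail. The part of $C$ labelled $e$ is
then an open arc joining the two vertices. Finally, in $C$ identify the point of each
$0$-tile whose label has dimension $\ge2$ with a vertex of that label.

\subsubsection{The surface}
Pair the ends of the $2$-cubes by type. Those of height $0$ are paired within each
$0$-tile, by (T1). Those over the two extremities of an interval of $V_1$ are paired among
themselves, each rigid end with one over the opposite extremity. This is possible because
the extremities have the same type. Join each pair by a band. The result is a neighborhood
of a curve $D_2$ in a surface, and the numbering in (C4) shows that $D_2$ is a divisor.

The color is constant along each boundary circle. Cap all circles of one color by a single
connected surface. This gives a closed surface $V_2$. The caps are arbitrary, and we put
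into them the extra cross-caps that will be needed in Step 2.

The union $\Gamma$ of the walls of level $1$ has a monomial map $r$ to $V_1$, given at the
corners by the placements, with exponents $1$ or $2$. We take it to be a diffeomorphism on
each rigid arc. The walls of level $0$ map to points of $C$.

\subsubsection{The threefold}
Pair the ends of the $3$-cubes in the same way. Those over an origin are paired along the
chains, and otherwise by (T1). Those over the two extremities of an arc of $D_2$ or $V_1$
are paired among themselves, the rigid ones across the arc. Joining the pairs by
$1$-handles gives a neighborhood of a graph in a $3$-manifold, containing pieces of walls.
Write $W$ and $E$ for the walls of levels $2$ and $1$.

Define a monomial map $p:W\to V_2$ near the graph, inducing the placements. Each curve in
$W$ needs one or two exponents, of which the placements prescribe the parities. We use $1$
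or $2$, except on the contracted curves $B_1,\dots,B_{n-1}$ of a chain. There we choose
positive pairs $(a_i,b_i)$, the orders of the equations $x,y$ of walls $1,2$, with the
prescribed parities and with $b_i/a_i$ strictly increasing. Along each arc of the $i$th
curve the function $|x|^{b_i}/|y|^{a_i}$ runs from $0$ to $\infty$, and we choose the units
so that it has no critical point. On the rigid arcs over arcs of $D_2$ we take $p$ to be a
diffeomorphism. Then $p$ is log \'etale along the chains and the rigid arcs.

Consider a top cell of $V_2$, and an ordered pair of labels. If the pair contains a
$3$-simplex and occurs in the color, it occurs once, by (T3). The corresponding pieces of
$W$ then cover a collar of the boundary of the cell with degree one, and we cap them with a
copy of the rest of the cell. If the pair contains no $3$-simplex, the corresponding
boundary circles of $W$ have the same degree mod $2$ over all boundary circles of the cell.
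They are therefore null-bordant in the cell, and we cap them with a surface mapping into
it.

Define $q:E\to V_1$ near the graph in the same way, with exponents $1$ or $2$ and with
$q=rp$ on $E\cap W$. One adjustment is needed. At a corner on $E\cap W$ we have
$rp=\pm t^b$, where $b$ may exceed the exponent $a$ chosen on $E$ by an even number. There
we put $q=\pm t^a(t^{b-a}+s^2)$, where $s$ defines $W$. Blowing up the corner on $E\cap W$
repeatedly, $(b-a)/2$ times, makes this monomial; we do so once $V_3$ is complete. Cap each
boundary circle of $E$ by a disc mapping into the appropriate interval of $V_1$. Cap the
walls of level $0$ by discs, and map them to points of $C$. All caps can be thickened,
because the coorientations trivialize the normal bundles along their boundaries.

We now have a compact $3$-manifold whose boundary components are labelled. In each
connected component the boundary has even euler characteristic, and the labels are
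connected to one another across walls. Two labels adjacent across a wall have a common
vertex, and their values of $\varphi$ have the same parity. For such a pair we may add a
copy of $\RP^2\times[-1,1]$ with these labels on its two sides, and with its middle wall
mapped to that vertex. By adding such pieces we make the euler characteristic of the
boundary even for each label separately. Fill in the boundary of each label by a
$3$-manifold. Finally blow up all corners and then all double curves, so that the walls
have no self-intersections. This gives $V_3$, with divisor $D_3$ and monomial maps $p$ and
$q$.

\subsubsection{Algebraic structures}
Apply Lemma \ref{l:mono} to the closed strata of $V_1$, then of $V_2$, then of $W$, then to
the remaining closed strata of $V_3$, each time in order of increasing dimension. The
target is the smallest closed stratum containing the image under $r$, $p$ or $q$, and is a
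point for the other strata. After each application extend the perturbation to the larger
strata. On $E\cap W$ we keep $q=rp$. All closed strata and the maps $p,q,r$ become
algebraic. By log \'etaleness, the rigid arcs and the cells of $W$ adjacent to a
$3$-simplex still map diffeomorphically.

By (C3), $\varphi$ is locally an integer polynomial in the signs of equations of the walls
of $V_3$. This property passes to the averages on the walls, which are connected. So by (B)
and induction on dimension, $\varphi$ is generically algebraically constructible on $V_3$.
Also by (C3), its parity is generically constant on each component of $V_2$ and $V_1$.

\subsection{Step 2. Construction of $Z$}
Consider a smooth arc across a top cell of $V_2$, with its ends at smooth points of $D_2$.
A \emph{lens} for it is a smooth circle in the closed cell, bounding a thin disc around the
arc and having simple tangency with $D_2$ at the two ends. Since $V_2$ is good, a smooth
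circle can be approximated by a nonsingular algebraic one with the same $2$-jets at two
given points.

We shall form quotients of $V_2\cup C$ by collapsing such circles, by gluing them to one
another through regular maps to $S^1$, and by identifying finitely many points. These
quotients are algebraic. Indeed, embed the resulting graph by functions which are constant
to high order at the finitely many special points. The map to it from the union of $D_2$ and
the circles is then regular, and (D) applies.

\subsubsection{The triangles}
Let $\tau$ be a triangle of $K$. By (T3), the closure of the part of $V_2\cup C$ labelled
$\tau$ is obtained from a compact surface $F$ with boundary $\partial\tau$, by identifying
finitely many interior points with boundary points. By (G4), $F$ is connected.

Join each of these interior points to its boundary point by an arc. Add loops, based at a
vertex of $\tau$, which cut $F$ into a disc. Choose the arcs and loops with disjoint
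interiors and transverse to $C$. Collapsing each of them to its boundary point turns the
part labelled $\tau$ into a disc with the same boundary.

The graph $C$ cuts these curves into arcs across cells of $V_2$. For each arc take a lens,
blow up $V_2$ at one point of the lens, and take the strict transform. These are the extra
cross-caps of Step 1. The blow-up joins the thin disc to the region outside it. So the
complement of the strict transform is homeomorphic to the complement of the original arc.
Make these circles algebraic, with matching tangency points on the two sides of each edge of
$C$, and collapse them in place of the arcs. We obtain a labelled algebraic set $Z_1$. Its
part with labels of dimension $\le2$ is semialgebraically homeomorphic to the $2$-skeleton of
$K$, preserving labels.

\subsubsection{The embedding}
The label of a limit of points of $Z_1$ labelled $\sigma$ is a face of $\sigma$. Take the
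barycentric subdivision of a triangulation of $Z_1$ adapted to the labels. Send each vertex
with a label of dimension $\ge3$ to a generic point of that simplex, and extend linearly.
This extends the identification of the $2$-skeleton to a label preserving map $Z_1\to X$. Off
a finite set it is injective, except for disjoint open arcs along which two sheets cross
inside a $3$-simplex.

Blow up points of $V_2$ so that the two preimages of each double arc become smooth arcs
across cells. Take an algebraic lens for each, and glue the two lenses by regular
diffeomorphisms to $S^1$ which match the ends. Move the two sheets in $X$ slightly, so that
they cross along one half of this circle and touch along the other half. Identify also the
finitely many remaining multiple points. The result is an algebraic set $Z$, embedded in $X$
compatibly with the labels and containing the $2$-skeleton.

Up to finite sets, $Z$ is a union of Zariski open subsets of components of $V_2$, of $V_1$
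and of the new circles. So the set where $\varphi|Z$ is odd is Zariski constructible. After
blowing up points of $V_3$ to keep $p$ regular, we have a regular map $D_3\to Z$. Thus $V_3$
is a labelled model over $Z$, with $\fr U_\sigma$ contained in the closed simplex $\sigma$.

\subsection{Step 3. Construction of $Y$}
For a $3$-simplex $\sigma$ let $U'_\sigma$ be its interior with $Z$ removed. Then condition
(a) of Proposition \ref{p:top} holds, and (b) is (T3).

Let $\omega$ be a $4$-simplex. The $2$-cells of $Z$ along which $U_\omega$ has an odd number
of sheets form a mod $2$ cycle in $\omega$. It bounds the mod $2$ cone from a generic interior
point. Triangulate $\omega$ compatibly with this cone, with $Z$, with $\fr U_\omega$ and with
the sheet numbers. Along each open triangle, push the sheets of the cone off in adjacent pairs
until at most one remains.

For a simplex $c\subset\fr U_\omega$ we may add a small $3$-sphere containing $c$, otherwise
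lying in the interior of $\omega$ and disjoint from everything else. This puts $c$ in the
frontier, and adds two sheets if $c$ is a triangle. In this way we achieve (a) and (b). The
resulting set is a $3$-manifold outside $Z$ and the $1$-skeleton of the triangulation. Add to
$Z$ each interior edge of the triangulation not already in it, together with a parallel arc.
This attaches circles at finitely many points, and $\varphi=0$ on the rest of each circle, so
$Z$ keeps its properties. Let $U'_\omega$ be what is left of our set outside $Z$.

It remains to arrange (c). For each label $\sigma$ of dimension $3$ or $4$, the function
$\Lambda\one_{U_\sigma}-\Lambda\one_{U'_\sigma}$ on $Z$ is killed by $\Lambda$, since
$\Lambda\Lambda=2\Lambda$. By (b) it is supported in dimension $\le1$, hence on a finite set.
Let $d_\sigma$ be its reduction mod $2$. Since $\int\Lambda=0$, the support of $d_\sigma$ has
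an even number of points. We claim that we may assume
\begin{equation}\label{e:parity}
\sum_{\varphi(\sigma)\text{ odd}}d_\sigma=0,\qquad
\sum_{\varphi(\sigma)\text{ even}}d_\sigma=0.
\end{equation}

The union of the $U_\sigma$ with $\varphi(\sigma)$ odd is Zariski constructible, so its link
function is even. The characteristic function of the union of the corresponding $U'_\sigma$ is
congruent to $\varphi-\varphi\one_Z$ mod $2$. Now $\Lambda\varphi=2\varphi$, and
$\Lambda(\varphi\one_Z)$ is even by (A). This proves the first equation.

If $\varphi(\sigma)$ is even, then $\sigma$ is a $4$-simplex or a face of one. So for the
second equation it suffices to be able to change $d_\omega$ at any two points of a $4$-simplex
$\omega$. Join the points by an edge path through the interior, in a fine triangulation. For
each edge add a small $3$-sphere through its two ends. Add to $Z$ a circle through these ends,
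made of one arc on the sphere and one arc off it, and add the rest of the sphere to
$U'_\omega$. At each end the link gains a once punctured $2$-sphere, so $d_\omega$ changes
there, and nowhere else. This proves the claim.

Form the bipartite graph joining each label $\sigma$ to the points in the support of
$d_\sigma$. By \eqref{e:parity}, for each parity of $\varphi$ all its degrees are even. So it
is a union of cycles $\sigma_1,v_1,\dots,\sigma_l,v_l$ with $\varphi$ of constant parity. For
each cycle add $\RP^2\times S^1$ to the model, dividing $S^1$ into arcs labelled $\sigma_i$ and
mapping the walls between them to the points $v_i$. This makes every $d_\sigma$ zero. It
preserves (a) and (b), and $\varphi$ is generically algebraically constructible on the new
components.

Put $Y=Z\cup\bigcup U'_\sigma$. It contains the $3$-skeleton, so $X\setminus Y$ is a
$4$-manifold. By Proposition \ref{p:top}, $Y$ has an algebraic structure extending that of $Z$,
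with $\varphi$ generically algebraically constructible in dimension $3$. On $Y\setminus Z$ the
function $\varphi$ is locally constant, so its parity is constant on each irreducible
component. Hence the set where $\varphi|Y$ is odd is Zariski constructible, and $X$ is
algebraic by Proposition \ref{p:43}. With Proposition \ref{p:finite}, this completes the proof
of Theorem \ref{t:main}. \qed

\begin{thebibliography}{KKNO}
\bibitem[A]{A} S. Akbulut, \emph{Real algebraic structures}, arXiv:math/0601105.
\bibitem[AK1]{AK1} S. Akbulut, H. King, \emph{The topology of real algebraic sets with
isolated singularities}, Ann. of Math. 113 (1981), 425--446.
\bibitem[AK2]{AK2} S. Akbulut, H. King, \emph{Topology of Real Algebraic Sets}, MSRI Publ.
25, Springer, 1992.
\bibitem[ABR]{ABR} C. Andradas, L. Br\"ocker, J. Ruiz, \emph{Constructible Sets in Real
Geometry}, Springer, 1996.
\bibitem[BD]{BD} R. Benedetti, M. Ded\`o, \emph{The topology of two-dimensional real
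algebraic varieties}, Ann. Mat. Pura Appl. 127 (1981), 141--171.
\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry},
Springer, 1998.
\bibitem[Bo]{Bo} I. Bonnard, \emph{Un crit\`ere pour reconna\^{\i}tre les fonctions
alg\'ebriquement constructibles}, J. Reine Angew. Math. 526 (2000), 61--88.
\bibitem[CS]{CS} M. Coste, M. Shiota, \emph{Nash triviality in families of Nash
manifolds}, Invent. Math. 108 (1992), 349--368.
\bibitem[Fe]{Fe} D. Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math.
France 131 (2003), 553--585.
\bibitem[GT]{GT} R. Ghiloni, A. Tancredi, \emph{Algebraicity of Nash sets and of their
asymmetric cobordism}, arXiv:1611.06120.
\bibitem[KKNO]{KKNO} U. Karras, M. Kreck, W. Neumann, E. Ossa, \emph{Cutting and Pasting
of Manifolds; SK-Groups}, Publish or Perish, 1973.
\bibitem[MP1]{MP1} C. McCrory, A. Parusi\'nski, \emph{Algebraically constructible
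functions}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997), 527--552.
\bibitem[MP2]{MP2} C. McCrory, A. Parusi\'nski, \emph{Topology of real algebraic sets of
dimension 4: necessary conditions}, Topology 39 (2000), 495--523.
\bibitem[MP3]{MP3} C. McCrory, A. Parusi\'nski, \emph{Algebraically constructible
functions: real algebra and topology}, arXiv:math/0202086.
\bibitem[PS]{PS} A. Parusi\'nski, Z. Szafraniec, \emph{Algebraically constructible
functions and signs of polynomials}, Manuscripta Math. 93 (1997), 443--456.
\bibitem[Pr]{Pr} M. Previte, \emph{The topology of four-dimensional real algebraic sets},
Ph.D. thesis.
\bibitem[Sc]{Sc} C. Scheiderer, \emph{Some remarks on orderings under finite field
extensions}, Pacific J. Math. 152 (1992).
\bibitem[Sh]{Sh} M. Shiota, \emph{Geometry of Subanalytic and Semialgebraic Sets},
Birkh\"auser, 1997.
\bibitem[Su]{Su} D. Sullivan, \emph{Combinatorial invariants of analytic spaces}, Lecture
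Notes in Math. 192, Springer, 1971, 165--168.
\end{thebibliography}
\end{document}
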